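\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{thmA}{Theorem \ref{thm:one}}
\newtheorem*{thmB}{Theorem \ref{thm:peano}}
\newtheorem*{thmC}{Theorem \ref{thm:triangles}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Chaotic plane sections and Peano curves]{Chaotic Plane Sections, Tiling Billiards,\\ and Peano Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
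We study the chaotic trajectories in Novikov's problem on plane sections of triply periodic surfaces. For surfaces of any genus, we show that under Boshernitzan's recurrence condition a chaotic component meets almost every plane in a single curve. For a typical component, this curve stays at bounded distance from a plane-filling curve, and converges to a random Peano curve under affine rescaling. We deduce that for almost every point of the Rauzy gasket, periodic tiling billiard trajectories approach closed Peano curves. This proves an almost-everywhere form of a conjecture of Baird-Smith, Davis, Fromm and Iyer.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{triply periodic surface} is a surface in $\R^3$ that is invariant under a lattice of translations. Cutting it by parallel planes produces curves, called \emph{trajectories}. Electrons in a metal in a magnetic field follow such curves, and Novikov's problem \cite{N82} asks what the unbounded ones look like. Tiling billiard trajectories on a triangle tiling are curves of the same kind (\S\ref{sec:helicoid}).

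Usually an unbounded trajectory stays near a straight line. The exceptions are the \emph{chaotic} trajectories, whose projections to the $3$-torus fill a subsurface of genus at least three, a \emph{chaotic component}. We describe their geometry for surfaces of any genus, under a mild assumption on saddle connections (Definition \ref{def:chaotic}).

Call a component \emph{recurrent} if its interval exchange transformation (IET) satisfies Boshernitzan's condition. This is the IET form of Masur's criterion for unique ergodicity. We show that it is also a criterion for connectedness:

\begin{thmA}
If a chaotic component is recurrent, then almost every plane contains exactly one of its trajectories.
\end{thmA}

The proof looks at the planes just below and just above a saddle. If there were several trajectories, two of them would run side by side below the saddle. Above the saddle the strip between them closes up into a long dead end, and this contradicts the ergodic theorem.

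Next we find the shape of the single trajectory. Here \emph{typical} means almost every, for any stationary renormalization of IETs (Definition \ref{def:stationary}). This covers every ergodic invariant probability measure of the Teichm\"uller flow, and every self-similar example.

\begin{thmB}
For a typical chaotic component, the trajectory in almost every plane stays at bounded distance from a Peano curve. There are exponents $\theta_1\ge\theta_2>0$ with $\theta_1+\theta_2=1$ such that pieces of length $L$, shrunk by factors of about $L^{\theta_1}$ and $L^{\theta_2}$ in two directions, converge in law to a random Peano curve when we average over scales.
\end{thmB}

Baird-Smith, Davis, Fromm and Iyer \cite[\S4.4]{BDFI} conjectured that on the triangle tiling associated to a point of the Rauzy gasket, trajectories passing closer and closer to the circumcenter have a fractal structure under rescaling. We prove this in the following form:

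\begin{thmC}
For almost every point of the Rauzy gasket, with respect to any ergodic invariant probability measure, every periodic trajectory stays at uniformly bounded distance from a union of at most three Peano arcs. Affine images of suitable periodic trajectories converge to a closed curve that fills a region of the plane.
\end{thmC}

We do not obtain a scaling limit at every point of the gasket, or for every recurrent component. Theorem \ref{thm:one} is false without some hypothesis, as we now recall.

\subsection{Background on chaotic sections}

Zorich \cite{Z84} and Dynnikov \cite{D97} showed that unbounded trajectories generically follow straight lines, and Dynnikov found the first chaotic example. The number of chaotic trajectories in a plane is tied to the number of ends of the leaves of a band complex \cite{D08}. Skripchenko \cite{S13} gave an example with one trajectory in almost every plane, and the self-similar case was explained in general:

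\begin{theorem*}\cite{DS14}
A typical leaf of a self-similar cooriented band complex of thin type has one end.
\end{theorem*}

The opposite behavior also occurs:

\begin{theorem*}\cite{DS15}
There are chaotic components of genus three whose typical plane sections consist of infinitely many trajectories.
\end{theorem*}

Most other results concern one family of genus three, parametrized by the Rauzy gasket \cite{DHS20}. It describes the triangle tilings with nonlinearly escaping trajectories \cite{HP18}. For this family, a Diophantine condition that makes the IET isomorphic to its three-letter coding is given in \cite{ACFH22}, diffusion rates are studied in \cite{AHS16}, and Rauzy fractals for typical parameters are constructed in \cite{BST19}. For the Arnoux--Yoccoz point, Arnoux \cite{A88} built a Peano curve, and Paris-Romaskevich \cite{P19} proved convergence of trajectories to the Rauzy fractal. The preprint \cite{P19} also states that every nonsingular exceptional trajectory visits every tile. The examples of \cite{DS15} lie in the gasket and show that this needs a hypothesis, and we do not use it.

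We borrow several ideas. Lemma \ref{lem:three} is the counting argument of Burton and Keane \cite{BK89}. The relation $\theta_1+\theta_2=1$ is obtained as in \cite{AHS16}. Our limit curves are instances of Bufetov's H\"older cocycles \cite{B14}. The comparison of areas in Proposition \ref{prop:inj} is standard for Rauzy fractals \cite{BST19}. In that theory one must assume or check a coincidence condition to see that the fractals do not overlap. Here Theorem \ref{thm:one} supplies it for all surfaces at once.

\section{Plane sections and interval exchange transformations}

\subsection{Chaotic components}

Let $\ell:\R^3\to\R$ be a linear function that is injective on $\Z^3$. We call it the \emph{height}, and write $\Pi_s=\{\ell=s\}$. Let $M\subset\R^3/\Z^3$ be a closed, two-sided, piecewise smooth surface. A hat denotes the preimage in $\R^3$ of $M$ or of a subsurface.

We assume that the height has finitely many \emph{singular points} on $M$. Near any other point, a height-preserving homeomorphism takes $\hat M$ to a vertical plane. Each singular point is an isolated extremum or a \emph{saddle}, modeled in the same sense on the graph of $\operatorname{Re}z^m$ with $m\ge2$. A saddle has $2m$ separatrices. These assumptions hold if $M$ is smooth and the height is Morse on it.

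A plane is \emph{regular} if it contains no singular point. A \emph{trajectory} is a component of the intersection of $\hat M$ with a regular plane. We call one side of $M$ positive, and orient the trajectories so that this side is on their left.

The trajectories project to leaves of the foliation of $M$ by the closed form $d\ell$. As for any such foliation, $M$ splits into finitely many annuli of closed leaves and finitely many \emph{minimal components}. The latter are compact subsurfaces, bounded by singular leaves, in which every infinite half-leaf is dense.

\begin{definition}\label{def:chaotic}
A saddle is \emph{free} if none of its separatrices ends at a singular point. A minimal component is \emph{chaotic} if it contains a free saddle.
\end{definition}

\begin{remark}
Suppose that the height is Morse and no leaf joins two different saddles. Then the other saddles of a component lie on its boundary loops, and by the Euler characteristic a free saddle exists exactly when the genus exceeds one. This is the usual meaning of chaotic.
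\end{remark}

From now on $C$ is a chaotic component. Until \S\ref{sec:triangles}, ``trajectory'' means a trajectory in $\hat C$.

\subsection{Marked points}

Choose an arc $I\subset C$ transverse to the foliation, and a lift $\hat I$ of it. The height identifies $\hat I$, and so $I$, with an interval. We no longer count as regular the countably many planes through the endpoints of the arcs $\hat I+v$, $v\in\Z^3$.

The point where $\Pi_s$ meets $\hat I+v$ is a \emph{marked point}, with \emph{coordinate} $s-\ell(v)\in I$. A trajectory that leaves a marked point of coordinate $x$ on $\hat I+v$ next meets $\hat I+v+f(x)$, for a step function $f:I\to\Z^3$. The first return map
\[
T(x)=x-\ell(f(x))
\]
is a minimal IET. Since $\ell$ is injective on $\Z^3$, the translation $T(x)-x$ determines $f(x)$.

\begin{lemma}\label{lem:marked}
The trajectories in a regular plane $\Pi_s$ correspond to the $T$-orbits in $(s+\ell(\Z^3))\cap I$. They form a locally finite family of properly embedded lines, and a disc of radius $R\ge1$ meets $O(R)$ of them.
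\end{lemma}

\begin{proof}
The coordinate is a bijection from the marked points of $\Pi_s$ to $(s+\ell(\Z^3))\cap I$. A unit disc contains boundedly many marked points, and the arcs between consecutive marked points have bounded diameter. As $T$ has no periodic points, the trajectories are proper lines and form a locally finite family. A trajectory that meets a disc must cross its boundary circle, so it has a marked point at bounded distance from that circle.
\end{proof}

\begin{definition}\label{def:rec}
Let $\ve_n$ be the smallest length of a maximal interval on which $T,T^2,\dots,T^n$ are all translations. The IET $T$ is \emph{recurrent} if $\limsup n\ve_n>0$. The component $C$ is \emph{recurrent} if $T$ is recurrent for some choice of $I$.
\end{definition}

The maps $T$ and $T^{-1}$ have the same numbers $\ve_n$. We use the theorem of Veech and Boshernitzan \cite{V87,B92} that a minimal recurrent IET is uniquely ergodic. See \cite{M92} for Masur's version, in terms of the Teichm\"uller flow.

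\section{A plane contains only one trajectory}

\subsection{Connectors}

A \emph{region} is a component of the complement of $\hat C$ in a regular plane. A \emph{connector with $k$ feet} is an arc ($k=2$) or a tripod ($k=3$), embedded in a plane $\Pi_s$, whose ends are marked points and which otherwise avoids $\hat C$.

\begin{lemma}\label{lem:family}
Let $k=2$ or $3$. Suppose that a set of planes of positive measure contain a region bounded by at least $k$ trajectories. Then there are an open interval $J\subset I$, a continuous family of connectors $\beta_y\subset\Pi_y$, $y\in J$, and a set $G$ of positive measure with compact closure in $J$, such that:
\begin{enumerate}
\item the first foot of $\beta_y$ is on $\hat I$, and the others are on fixed translates of $\hat I$;
\item for $y\in G$, the feet lie on $k$ different trajectories;
\item the connectors $\beta_y+v$, for $y\in J$ and $v\in\Z^3$, are pairwise disjoint.
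\end{enumerate}
\end{lemma}

\begin{proof}
Each such region contains a connector with feet on $k$ different trajectories, which we can translate to have its first foot on $\hat I$. There are countably many choices for the translates of $\hat I$ that carry the other feet. So one choice works for a set $Y$ of heights of positive measure.

Take a density point $y_0\in Y$ and a connector at that height. Since $\hat C$ is closed, and is a product near the feet, the connector extends to a family over an interval $J\ni y_0$. Let $G$ be the part of $Y$ in the middle third of $J$. If $\beta_y+v$ meets $\beta_{y'}$, then $|v|$ is bounded and $|\ell(v)|\le|J|$. For short $J$ this forces $v=0$.
\end{proof}

\begin{lemma}\label{lem:three}
In almost every plane, every region is bounded by at most two trajectories.
\end{lemma}

\begin{proof}
If not, apply Lemma \ref{lem:family} with $k=3$. There are at least $cR^2$ vectors $v\in\Z^3$ with $|v|\le R$ and $\ell(v)$ in a fixed, large enough interval. By Fubini's theorem, some regular plane contains $N\ge c'R^2$ of the tripods $\beta_y+v$ with $y\in G$, all in a disc of radius $O(R)$. Their feet lie on $N'=O(R)$ trajectories, by Lemma \ref{lem:marked}.

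On each of these trajectories, contract to a point a compact arc containing the feet. We get a simple bipartite planar graph with $N+N'$ vertices and $3N$ edges. Euler's formula gives $3N\le2(N+N')$, which fails for large $R$.
\end{proof}

\subsection{Trajectories near a free saddle}

Now suppose that $T$ is recurrent, and let $z\in\hat C$ be a lift of a free saddle. On each separatrix of $z$, choose a marked point $u_0$ beyond which the separatrix meets no endpoint of a translate of $\hat I$. This is possible because the separatrix projects injectively to $M$. Let $u_1,u_2,\dots$ be the marked points that follow, moving away from $z$. They tend to infinity. We use the same names for their coordinates.

Write $u_j(\eta)$ for the point at height $\ell(z)+\eta$ on the translate of $\hat I$ through $u_j$. Its coordinate is $u_j+\eta$.

\begin{lemma}\label{lem:ribbon}
There are $c>0$ and arbitrarily large $L$ such that, with $w=c/L$, the following hold for every separatrix of $z$.
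\begin{enumerate}
\item If $|\eta|<w$ and the plane at height $\ell(z)+\eta$ is regular, then $u_0(\eta),\dots,u_L(\eta)$ are consecutive marked points of a trajectory.
\item The intervals $(u_j-w,u_j+w)$, $0\le j\le L$, are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an incoming separatrix. For an outgoing one, use $T^{-1}$. For small $\eta$, the trajectory through $u_0(\eta)$ passes $z$ and leaves along one of the two neighboring separatrices, depending on the sign of $\eta$. These separatrices have no marked point in common. So for some fixed $k$, one of $T,\dots,T^k$ is discontinuous at $u_0$.

The map $T^j$ is continuous at $u_j$ and sends it to $u_0$. Hence, with $L=n-k$, each of $u_0,\dots,u_L$ is an endpoint of the intervals in Definition \ref{def:rec}. These points are distinct, so they are at least $\ve_n$ apart. Also $T,\dots,T^L$ are translations on the intervals of length $\ve_n$ on both sides of $u_L$, and are continuous at $u_L$. So both claims hold for $w\le\ve_n/2$, and recurrence gives the lemma.
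\end{proof}

\begin{theorem}\label{thm:one}
If a chaotic component is recurrent, then almost every plane contains exactly one of its trajectories.
\end{theorem}

\begin{proof}
Every regular plane contains at least one. Suppose that a set of planes of positive measure contain more. Apply Lemma \ref{lem:family} with $k=2$, and call the arcs $\beta_y+v$ \emph{bridges}. Renaming the sides of $M$ if necessary, we may assume that bridges leave their first foot on the positive side. Call a marked point \emph{good} if its coordinate is in $G$. The bridge that starts at a good point ends on a different trajectory.

We will twice use the following fact. Suppose that a simple arc leaves a trajectory $\Gamma$ on its positive side, avoids $\hat C$, and comes back to $\Gamma$. Together with an arc $\gamma\subset\Gamma$ it bounds a disc on the positive side of $\Gamma$, which we call a \emph{dead end}. No other trajectory meets this disc, since trajectories are unbounded. So the bridge from a good interior point of $\gamma$ must meet the arc that closes the dead end.

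\emph{Step 1: choosing two planes.} Take a large $L$ as in Lemma \ref{lem:ribbon}. Let $N_L\subset I$ be the set of points whose first $\lfloor L/10\rfloor$ iterates avoid $G$. Since $T$ is ergodic, $|N_L|\to0$.

Fix a separatrix and one of the index ranges $[1,L/3]$ and $[2L/3,L]$. If no $u_j(\eta)$ in this range is good, then $u_j+\eta\in N_L$ for at least $L/10$ indices $j$. By Lemma \ref{lem:ribbon}(2), the set of such $\eta\in(-w,w)$ has measure at most $10|N_L|/L=o(w)$. So we can choose $\eta$ with $0<|\eta|<w$ such that the planes $\Pi^\pm$ at heights $\ell(z)\pm\eta$ have these properties:
\begin{itemize}
\item both are regular and satisfy Lemma \ref{lem:three};
\item in both, every separatrix has a good point in each of the two ranges.
\end{itemize}

In a fixed small neighborhood $U$ of $z$, each of these planes meets $\hat M$ in $m$ arcs around a central area. The central area is on the positive side in one of the planes. Changing the sign of $\eta$, we assume that this is $\Pi^-$. Any two of the $m$ arcs in $\Pi^-$ can be joined by an arc through the central area, which we call a \emph{neck}. Since $L$ is large, bridges from points of index at least $2L/3$ are far from $z$ and do not meet $U$.

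\emph{Step 2: the $m$ arcs in $\Pi^-$ lie on different trajectories.} Suppose that two lie on the same one. A neck between them closes a dead end. Its boundary arc $\gamma$ leaves $U$ along an outgoing separatrix and comes back along an incoming one. Different separatrices meet different translates of $\hat I$, so $\gamma$ passes through all the points $u_0(-\eta),\dots,u_L(-\eta)$ of the first before it reaches the point $u_0(-\eta)$ of the second. Thus $\gamma$ contains a good point of index at least $2L/3$. Its bridge misses the neck, a contradiction.

\emph{Step 3: a long strip in $\Pi^-$.} By Step 2 and Lemma \ref{lem:three}, $m=2$, and the region containing the neck is the strip between two trajectories $\Gamma$ and $\Gamma'$. The neck cuts it into two half-strips. One of them is bounded by the half of $\Gamma$ that follows an incoming separatrix, with marked points $u_j$, and the half of $\Gamma'$ that follows a neighboring outgoing separatrix, with marked points $u'_j$.

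Take good points $u_i(-\eta)$ and $u'_j(-\eta)$ with $i,j\in[2L/3,L]$. Their bridges miss the neck, so each crosses the half-strip from one side to the other. They are disjoint, so one of them is nearer to the neck on both sides. Say it is the bridge from $u_i(-\eta)$; the other case is symmetric. It ends at a marked point of $\Gamma'$ that is far from $z$ and comes before $u'_j(-\eta)$. So it ends at $u'_{j'}(-\eta)$ for some $j'\le L$.

\emph{Step 4: a dead end in $\Pi^+$.} On the other side of the saddle, the two separatrices of Step 3 are followed by the same trajectory. It passes in order through
\[
u_L(\eta),\dots,u_0(\eta),\ u'_0(\eta),\dots,u'_L(\eta).
\]
Since $G$ has compact closure in $J$ and $\eta$ is small, the bridge of Step 3 persists in $\Pi^+$, where it joins $u_i(\eta)$ to $u'_{j'}(\eta)$. It now closes a dead end, whose boundary contains the points $u_k(\eta)$ with $1\le k\le L/3$. One of these is good. Its bridge must meet the bridge that closes the dead end, but bridges are disjoint. This contradiction proves the theorem.
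\end{proof}

\section{From trajectories to Peano curves}\label{sec:peano}

\begin{definition}
A \emph{Peano curve} is a continuous proper map $\Phi$ from $\R$ onto a plane, which sends length to a constant multiple of area, and under which almost every point has exactly one preimage. A \emph{Peano arc} is its restriction to a compact interval of positive length.
\end{definition}

The image of a Peano arc $\Phi|_{[s,t]}$ is the closure of its interior. Indeed, the complement of the closed set $\Phi(\R\setminus(s,t))$ is an open subset of $\Phi([s,t])$ of positive area, and the same holds for every subinterval.

\subsection{Stationary renormalization}

\begin{definition}\label{def:stationary}
A \emph{stationary renormalization} is an invertible ergodic system $(\Omega,\mu,S)$ on a standard probability space, with the following measurable data.
\begin{enumerate}
\item A minimal IET $T_\omega$ of $[0,1)$, with a finite partition into intervals on which it is a translation.
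\item A number $r_\omega\in(0,1]$, with $0<\int-\log r_\omega\,d\mu<\infty$.
\end{enumerate}
We require that $T_{S\omega}$ be the first return map of $T_\omega$ to $[0,r_\omega)$, rescaled. We also require that on each interval of its partition, the $T_\omega$-itinerary up to the first return be constant.

A chaotic component has \emph{type} $\omega$ if its return map to some arc is $T_\omega$, up to an affine change of coordinate.
\end{definition}

\begin{example}
A self-similar IET gives a stationary renormalization in which $\Omega$ is a point. An ergodic invariant probability measure of the Teichm\"uller flow gives one by Rauzy--Veech induction \cite{V82,B14}. Lemma \ref{lem:stationary} gives one for every ergodic measure on the Rauzy gasket.
\end{example}

Let $B_\omega(\alpha,\beta)$ be the number of visits of the interval $\alpha$ of $T_{S\omega}$ to the interval $\beta$ of $T_\omega$ before its first return. A component of type $\omega$ also has type $S^n\omega$ for $n\ge0$. So we may replace $S$ by its first return map to a subset, or by an ergodic component of a power.

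\begin{lemma}\label{lem:accel}
After such replacements, all the partitions are indexed by one alphabet $\A$, the matrices $B_\omega$ are positive, $\int\log\|B_\omega\|\,d\mu<\infty$, and there is a constant $K$ with $B_\omega(\alpha,\beta)\le KB_\omega(\alpha',\beta)$ for all $\alpha,\alpha',\beta$.
\end{lemma}

\begin{proof}
By minimality, orbits visit every interval of $T_\omega$ before returning to a short enough $[0,r)$. So for almost every $\omega$, some product $B_{S^{m-1}\omega}\cdots B_\omega$ is positive. Hence there are $m$, $K$ and a set $\Omega_0$ of positive measure on which the number of intervals is constant and the product of the $m$ preceding matrices has entries in $[1,K]$.

Use an ergodic component of the $m$th power of the return map to $\Omega_0$. By Kac's lemma, the new $-\log r$ is integrable. Each new matrix is a matrix with entries in $[1,K]$ times a nonnegative matrix with no zero column. So it is positive, and its rows agree within a factor $K$. The row sums are the return times to $[0,r)$, whose average is $1/r$, so they are at most $K/r$.
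\end{proof}

Fix a typical $\omega$. For $k\in\Z$, rescale $T_{S^k\omega}$ to a map $T_k$ of $I_k=[0,|I_k|)$, so that $I_0=[0,1)$ and $T_{k+1}$ is the first return map of $T_k$ to $I_{k+1}\subset I_k$. Let $\lambda_k,\delta_k\in\R^\A$ list the lengths and the translations of its intervals. With $B_k=B_{S^k\omega}$ and $\chi=\int-\log r\,d\mu$, we have
\[
\delta_{k+1}=B_k\delta_k,\qquad\lambda_k=B_k^{\mathsf T}\lambda_{k+1},\qquad|I_k|=e^{-k\chi+o(|k|)},\qquad\|B_k\|=e^{o(|k|)}.
\]

\begin{lemma}\label{lem:h}
There are positive vectors $h_k$ with $h_{k+1}=B_kh_k$ and $\lambda_k\cdot h_k=1$. The vector $|I_k|h_k$ depends only on $S^k\omega$, and has entries in $[1/K,K]$. There is $\rho<1$ such that if $\lambda_0\cdot g=0$, then
\[
|B_{n-1}\cdots B_0\,g|=O(\rho^n|g|/|I_n|).
\]
\end{lemma}

\begin{proof}
Each $B_k$ sends positive vectors to vectors whose entries agree within a factor $K$. By Birkhoff's theorem it contracts Hilbert's projective metric by a fixed factor $\rho<1$. So the cones $B_{k-1}\cdots B_{k-j}\R_+^\A$ shrink to a ray as $j\to\infty$, and we take $h_k$ on it with $\lambda_k\cdot h_k=1$.

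For $g\ge0$ we have $B_{n-1}\cdots B_0g=c_n(1+O(\rho^n))h_n$ entrywise. Pairing with $\lambda_n$ gives $c_n=(1+O(\rho^n))\lambda_0\cdot g$. For general $g$, apply this to the positive and negative parts.
\end{proof}

\begin{lemma}\label{lem:rec}
Almost every $T_\omega$ is recurrent.
\end{lemma}

\begin{proof}
The return times of $T_0$ to $I_n$ agree within a factor $K$, so the smallest one, $N$, is at least $1/(K|I_n|)$. Cut $I_n$ into the intervals on which the first two letters of the $T_n$-itinerary are constant. The shortest has length $g(S^n\omega)|I_n|$, for a positive measurable function $g$. The images of these intervals under $T_0$ before their return partition $I_0$, and $T_0,\dots,T_0^N$ are translations on each image. So $N\ve_N\ge g(S^n\omega)/K$, and Poincar\'e recurrence finishes the proof.
\end{proof}

\subsection{The exponents}

\begin{definition}
An IET of $I$ is \emph{full} if the group $P\subset\R$ generated by its translations has rank three, and the orbit of almost every $x$ is all of $(x+P)\cap I$.
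\end{definition}

A dense subgroup of $\R$ is generated by the differences of the points of one of its cosets in any interval. So by Theorem \ref{thm:one} and Lemma \ref{lem:marked}, a recurrent return map of a chaotic component is full, with $P=\ell(\Z^3)$. For the same reason, the return map of a full IET to a subinterval is full, with the same $P$.

Thus the set of $\omega$ with $T_\omega$ full is forward invariant, and has measure $0$ or $1$. \emph{We assume from now on that the types of chaotic components do not form a null set.} By Lemma \ref{lem:rec} the measure is then $1$, so for a typical $\omega$ all the $T_k$ are full, with a common group $P$.

On the three-dimensional space $\Hom(P,\R)$, define the norms $\|\varphi\|_k=|(\varphi(\delta_k(\alpha)))_{\alpha\in\A}|$. This identifies $\Hom(P,\R)$ with a subspace $V_k\subset\R^\A$ that depends only on $S^k\omega$, and $B_kV_k=V_{k+1}$.

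\begin{lemma}\label{lem:exp}
The Lyapunov exponents of $B$ on $V$ are $\theta_1\chi$, $\theta_2\chi$ and $-\chi$, where $\theta_1\ge\theta_2>0$ and $\theta_1+\theta_2=1$. The exponent $-\chi$ belongs to the inclusion $\iota:P\to\R$.
\end{lemma}

\begin{proof}
The determinant of $B_k:V_k\to V_{k+1}$ is, up to sign, the ratio of the covolumes of $\Hom(P,\Z)$ in the norms $\|\cdot\|_{k+1}$ and $\|\cdot\|_k$. So its logarithm is a coboundary. It is bounded above by $3\log\|B_k\|$, and therefore is integrable with integral zero. It follows that $\log\|(B_k|_{V_k})^{-1}\|$ is integrable too. Oseledets' theorem applies, and the exponents sum to zero. Since $\|\iota\|_k/|I_k|$ is a positive function of $S^k\omega$, the exponent of $\iota$ is $-\chi$.

It remains to show that every exponent is less than $\chi$. Let $D=\sum_\alpha\delta_0(\alpha)\otimes\lambda_0(\alpha)\in P\otimes_\Z\R\cong\R^3$. By the ergodic theorem, $T_0^jx-x$ is $jD+o(|j|)$ in this space. If $D\ne0$, the orbit of $x$ contains $O(R)$ points $x+q$ with $q\in P$ of norm at most $R$. But $(x+P)\cap I_0$ contains at least $cR^2$ such points, and $T_0$ is full. So $D=0$. This says that $V_0\perp\lambda_0$, and by Lemma \ref{lem:h} the exponents are at most $\chi+\log\rho$.
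\end{proof}

Let $E\subset\Hom(P,\R)$ be the Oseledets plane of the positive exponents. Choose, measurably in $\omega$, a basis of $E$ orthonormal for $\|\cdot\|_0$, and view it as a homomorphism $p:P\to\R^2$. The basis chosen for $S^n\omega$ is $D_np$, where $D_n$ is a $2\times2$ matrix with singular values $e^{-n\theta_i\chi+o(n)}$. For every $\ve>0$,
\begin{equation}\label{eq:small}
|p(\delta_k(\alpha))|=O(e^{-|k|(\theta_2\chi-\ve)})\qquad(k\le0).
\end{equation}
The points $(p(q),q)$, $q\in P$, form a lattice in $\R^2\times\R$. Let $1/c_0$ be its covolume.

\subsection{The limit curves}

Fix $x\in I_0$ and $k\le0$. Traverse the $T_k$-orbit of $x$, starting at time $0$, and let a step from the interval $\alpha$ take time $h_k(\alpha)$. At the time when we reach $T_k^jx$, set
\[
\Phi_x(t)=p(T_k^jx-x).
\]
Since $h_{k+1}=B_kh_k$, these definitions agree for different $k$. They define $\Phi_x$ on a dense set of times. For $k>0$, the visits of the orbit to $I_k$ likewise cut time into \emph{steps of level $k$}.

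\begin{lemma}\label{lem:holder}
The map $\Phi_x$ extends to a continuous proper curve, locally H\"older of every exponent less than $\theta_2$. Its restriction to a step of level $k$ from the interval $\alpha$ depends only on $k$ and $\alpha$, up to translation.
\end{lemma}

\begin{proof}
A step of level $k$ consists of $e^{o(|k|)}$ steps of level $k-1$, in an order determined by $\alpha$. This gives the last claim. Summing \eqref{eq:small} over the lower levels shows that on a step of level $k\le0$, the oscillation of $\Phi_x$ is $O(e^{-|k|(\theta_2\chi-2\ve)})$. Such a step lasts for time $e^{-|k|\chi+o(|k|)}$. This gives the extension and the H\"older bound. The curve is proper because the points $p(q)$ with $x+q\in I_0$ are locally finite, and each is used by at most one step of level $0$.
\end{proof}

\begin{proposition}\label{prop:area}
For almost every $x$, the curve $\Phi_x$ is onto $\R^2$ and sends length to $c_0$ times area.
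\end{proposition}

\begin{proof}
A nonzero $\varphi\in\Hom(P,\Z)$ has $\|\varphi\|_k\ge1$ for all $k$, so it is not in $E$. Hence no nontrivial character of the torus $(\R^2\times\R)/\{(p(q),q)\}$ is constant in the direction $\{0\}\times\R$, and the flow in that direction is uniquely ergodic. So for a compactly supported Lipschitz function $\psi$ and intervals $J$,
\begin{equation}\label{eq:weyl}
\sum_{q\in P\cap J}\psi(p(q))=c_0|J|\int\psi+o(|J|)\qquad(|J|\to\infty),
\end{equation}
uniformly in the position of $J$. The sum is always $O(|J|+1)$.

Suppose that the $T_0$-orbit of $x$ is $(x+P)\cap I_0$. Every $T_k$-orbit enters $I_0$, so for $k\le0$ the $T_k$-orbit of $x$ is $(x+P)\cap I_k$. As $k\to-\infty$ the steps shrink, $|I_k|\to\infty$ and $h_k\le K/|I_k|$. Writing $I_k^\alpha$ for the intervals of $T_k$, we get
\[
\int_\R\psi(\Phi_x(t))\,dt=\sum_\alpha h_k(\alpha)\sum_{x+q\in I_k^\alpha}\psi(p(q))+o(1)=c_0(\lambda_k\cdot h_k)\int\psi+o(1),
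\]
by \eqref{eq:weyl}. Since $\lambda_k\cdot h_k=1$, length goes to $c_0$ times area. The image is then dense, and it is closed because $\Phi_x$ is proper.
\end{proof}

Let $X=\{(x,t_0):x\in I_0^\alpha,\ 0\le t_0<h_0(\alpha),\ \alpha\in\A\}$, with Lebesgue measure of total mass $1$. This is the space of the suspension flow of $T_0$. Cutting the flow lines at their visits to $I_n$ identifies it with the suspension of $T_n$ with roof $h_n$, preserving the measure and the flow.

\begin{proposition}\label{prop:inj}
For almost every $x$, the curve $\Phi_x$ is a Peano curve.
\end{proposition}

\begin{proof}
For $k\in\Z$, let $a_k(\alpha)$ be $c_0$ times the area of the image of a step of level $k$ from $\alpha$. Then $a_{k+1}\le B_ka_k$, so $Z_k=\lambda_k\cdot a_k$ satisfies $Z_{k+1}\le Z_k$. The number $Z_k$ does not change if we change the basis of $E$ or rescale the intervals, because $c_0$ compensates. So it is a finite function of $S^k\omega$, and by Poincar\'e recurrence $Z_{k+1}=Z_k$. As $\lambda_{k+1}>0$, this forces $a_{k+1}=B_ka_k$. Therefore two different steps of level $k$ inside one step of a higher level have images that meet in a null set.

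The set of points of $X$ whose flow line meets $I_n$ within time $\pm t$ has measure at most $2t|I_n|$, which tends to $0$. So for almost every $x$, any two steps lie in a common step of higher level. Then the images of any two steps of the same level meet in a null set. A point with two preimages lies in such an intersection for very negative $k$, so these points form a null set. Lemma \ref{lem:holder} and Proposition \ref{prop:area} give the rest.
\end{proof}

Let $Q_\omega$ be the law of the curve $t\mapsto\Phi_x(t_0+t)-\Phi_x(t_0)$, for $(x,t_0)$ uniform in $X$. Set $Q=\int Q_\omega\,d\mu$. We give the space of curves the topology of locally uniform convergence.

On a component of type $\omega$, parametrize each trajectory so that the passage from a marked point in the interval $\alpha$ to the next takes time $h_0(\alpha)$. Up to a bounded factor, time counts marked points. A point of $X$ then gives a trajectory with a base point, which we call \emph{random} if the point of $X$ is uniform.

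\begin{theorem}\label{thm:peano}
Fix a stationary renormalization for which the types of chaotic components do not form a null set. There are exponents $\theta_1\ge\theta_2>0$ with $\theta_1+\theta_2=1$, and a probability measure $Q$ on Peano curves, such that the following hold for almost every $\omega$ and every chaotic component of type $\omega$.
\begin{enumerate}
\item Almost every plane contains exactly one trajectory $\gamma$. There is a Peano curve $\Phi$ in that plane, locally H\"older of every exponent less than $\theta_2$, with $|\gamma(t)-\Phi(t)|$ bounded for $t\in\R$. The bound does not depend on the plane.
\item There are scales $L_n=e^{n\chi+o(n)}$ and linear maps $A_n:\ker\ell\to\R^2$, with singular values $L_n^{-\theta_1+o(1)}$ and $L_n^{-\theta_2+o(1)}$, with the following property. If $\gamma$ is random and $n$ is uniform in $\{1,\dots,N\}$, then the law of
\[
t\mapsto A_n\big(\gamma(L_nt)-\gamma(0)\big)
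\]
converges to $Q$ as $N\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first sentence of (1) follows from Lemma \ref{lem:rec} and Theorem \ref{thm:one}. Rescale $\ell$ so that $P=\ell(\Z^3)$. The homomorphism $v\mapsto p(-\ell(v))$ on $\Z^3$ extends to a linear map $A:\R^3\to\R^2$. The map $(A,\ell)$ takes $\Z^3$ to a lattice, so $A$ is an isomorphism on $\ker\ell$.

Let $\gamma$ start on $\hat I$ at coordinate $x$. Its $j$th marked point lies on $\hat I+v$ with $-\ell(v)=T^jx-x$, and $Av=p(T^jx-x)$. Both $\gamma$ and $\Phi_x$ move a bounded distance during one step. So
\begin{equation}\label{eq:shadow}
A(\gamma(t)-\gamma(0))=\Phi_x(t)+O(1),
\end{equation}
uniformly in $x$ and $t$. With Lemma \ref{lem:holder} and Proposition \ref{prop:inj}, this proves (1).

For (2), put $L_n=1/|I_n|$ and $A_n=D_nA$. If $\Phi$ has law $Q_\omega$, then $t\mapsto D_n\Phi(L_nt)$ has law $Q_{S^n\omega}$, by the identification of the suspensions. By \eqref{eq:shadow}, this curve differs from the rescaled trajectory by $O(\|D_n\|)$, which tends to $0$. Finally $\frac1N\sum_{n\le N}Q_{S^n\omega}\to Q$, by the ergodic theorem applied to a countable convergence-determining family of test functions.
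\end{proof}

\section{Results about tiling billiards}\label{sec:triangles}

The \emph{Rauzy gasket} $\mathcal R$ is the set of positive $x=(x_1,x_2,x_3)$ with sum $1$ for which the following step can be repeated forever: one entry exceeds the sum of the other two, and we subtract that sum from it. Write $x^{(n)}$ for the result of $n$ steps, and
\[
b_n=x_1^{(n)}+x_2^{(n)}+x_3^{(n)},\qquad a_i^{(n)}=b_n-x_i^{(n)},\qquad R(x)=x^{(1)}/b_1.
\]
For $x\in\mathcal R$ the entries are rationally independent, each of them is the largest infinitely often, and $b_n\to0$ \cite[\S2]{DHS20}. The tiling of $x$ is the triangle tiling with angles $\pi a_i/2$, where $a_i=a_i^{(0)}=1-x_i$. Its tiles are acute.

\subsection{Trajectories as plane sections}\label{sec:helicoid}

We recall the folding of \cite[\S2.2]{BDFI}. It maps every tile isometrically to a triangle inscribed in one circle, and maps each trajectory into a chord, which subtends an angle $\tau$. Identify the circle with $\R/2\Z$. Let $e_1,e_2,e_3$ be the edge vectors of a positively oriented tile, taken counterclockwise. The vertices form a lattice, and the vertex $v$ folds to $\varphi(v)$, where $\varphi$ is the homomorphism with $\varphi(e_i)=a_i$.

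Put $\kappa=|\tau-\pi|/\pi$, and choose $s$ so that the shorter arc of the chord is $(-s,1-\kappa-s)$. Give $v$ the \emph{level} $\varphi(v)+s\bmod2$, and color it black if its level is in $(0,1-\kappa)$. The trajectories that fold into the chord cross exactly the edges with one black end.

For $\kappa=0$ we get the \emph{central} trajectories, which pass through the circumcenters. They form the zero set of the function $g(\cdot,s)$ that is affine on each tile and equals $\sin\pi(\varphi(v)+s)$ at each vertex $v$. The zero set of $g$ in $\R^2\times\R$ is Dynnikov's helicoid \cite{P21}. It is invariant under the lattice of vectors $(v,\sigma)$ with $\sigma\equiv-\varphi(v)\pmod2$, and the height $s$ is injective on this lattice.

Its singular points are the vertices of level $0$ or $1$. The six neighbors of such a vertex alternate in sign, so these are saddles with $m=3$. The return map of the foliation is an Arnoux--Rauzy IET \cite{HP18}, which for $x\in\mathcal R$ is minimal and has no saddle connections (\cite{AR91}, and \cite[Proposition 3.1]{DHS20} with its proof). So the whole surface is one chaotic component.

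\subsection{Contracting the black graph}

\begin{definition}
The graph $\G_n(\kappa)$ has vertex set $(0,b_n-\kappa)$, and has an edge of \emph{type $i$} from $y$ up to $y+a_i^{(n)}$ whenever both are vertices. At each vertex, the half-edges that are present are cyclically ordered as
\[
+1,\ -3,\ +2,\ -1,\ +3,\ -2,
\]
where $+i$ goes up and $-i$ goes down. A \emph{boundary walk} arrives along a half-edge and leaves along the next one.
\end{definition}

We ignore the countably many components in which some inequality below is an equality. Since $0<a_i<1$, the levels identify the clusters of black vertices with components of $\G_0(\kappa)$. No tile has three black vertices, so the trajectories are the boundary walks. An isolated vertex is surrounded by a trajectory of period six.

The next lemma is the fully subtractive algorithm in geometric form; compare \cite{L93,BJJP13}.

\begin{lemma}\label{lem:contract}
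Let $x_i^{(n)}$ be the largest entry, and let $W$ be the set of vertices of $\G_n(\kappa)$ above $b_{n+1}-\kappa$. Each vertex of $W$ is isolated or has a downward edge of type $i$. Deleting these isolated vertices and contracting these edges gives $\G_{n+1}(\kappa)$, with its cyclic orders. If $\kappa=0$, nothing is deleted.
\end{lemma}

\begin{proof}
The cyclic order is symmetric under cyclic permutations of the types, so let $i=1$ and drop the superscript. Then $a_1$ is the smallest of the $a_j$, we have $b_{n+1}=b_n-a_1=x_1$, and the new numbers $a_j$ are $a_1$, $a_2-a_1$, $a_3-a_1$.

A vertex $y\in W$ has no upward edge. If $y<a_1$ it has no downward edge either, and this cannot happen for $\kappa=0$, since $x_1>a_1$. Otherwise it is joined to $y-a_1\notin W$. Every edge of type $2$ or $3$ has its upper end in $W$, because $a_2,a_3>x_1$. The contraction lowers this end by $a_1$, which gives the edges of $\G_{n+1}(\kappa)$. At $y-a_1$ it replaces the half-edge $+1$ by those of $-2,-3$ that are present at $y$, in this order. The result is the required cyclic order, with $+1$ absent.
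\end{proof}

\begin{lemma}\label{lem:stationary}
Let $\nu$ be an ergodic $R$-invariant probability measure on $\mathcal R$. Its natural extension carries a stationary renormalization in which the helicoid of $x$ has type $\omega$ for every $\omega$ above $x$.
\end{lemma}

\begin{proof}
The edges of type $1$ in $\G_0(0)$ have lower ends $y\in(0,x_1)$. For each of them, take the midpoint of the segment of trajectory that runs up along it in the adjacent tile. These points form a transversal arc with coordinate $y$. Let $T_\omega$ be the return map to it, rescaled. Partition the arc according to the word of directed edge types in the boundary walk until the return. Each word is defined by finitely many inequalities on $y$, so it gives an interval on which $T_\omega$ is a translation. By minimality there are finitely many words.

The contraction keeps the lower ends of edges in place, and the edges of type $1$ that survive are those with $y<x_1^{(1)}$. So by Lemma \ref{lem:contract}, $T_{S\omega}$ is the return map to the initial subinterval of relative length $r_\omega=x_1^{(1)}/x_1$. The cyclic order determines which contracted edges are traversed between two consecutive half-edges of a walk in $\G_1(0)$. So the new word determines the old word, and hence the $T_\omega$-itinerary.

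Finally, $-\log r_\omega=-\log b_1+\log x_1-\log(Rx)_1$ is nonnegative, and differs from the bounded positive function $-\log b_1$ by a coboundary. So it has the same finite, positive integral.
\end{proof}

\subsection{Periodic trajectories}

Let $\kappa>0$. A \emph{port} of $\G_n(\kappa)$ is a pair $(y,j)$, with $y$ a vertex, such that $b_n-\kappa<y+a_j^{(n)}<b_n$. It is an edge of $\G_n(0)$ that leaves $\G_n(\kappa)$.

\begin{lemma}\label{lem:ports}
Every component of $\G_0(\kappa)$ is a finite tree with at most three ports. If $b_n\le\kappa$, it has at most $2^n$ vertices.
\end{lemma}

\begin{proof}
When $b_n\le\kappa$ the graph $\G_n(\kappa)$ is empty. So by Lemma \ref{lem:contract}, each component is contracted to an isolated vertex in fewer than $n$ steps. This gives the tree and the bound on its size. An isolated vertex has at most three ports, so it is enough to show that contraction does not decrease the number of ports of a component that is not deleted.

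Use the notation of Lemma \ref{lem:contract}, with $i=1$. A port $(y,1)$ has $y\in W$, and $(y-a_1,1)$ is a port after the contraction. A port $(y,j)$ with $j\ne1$ has $y<x_j<a_1$. So $y\notin W$, since otherwise $y$ would be deleted, and $(y,j)$ is still a port afterwards. This correspondence is injective.
\end{proof}

\begin{theorem}\label{thm:triangles}
Let $\nu$ be an ergodic $R$-invariant probability measure on the Rauzy gasket. For $\nu$-almost every $x$, the following hold on the tiling of $x$.
\begin{enumerate}
\item Almost every central trajectory visits every tile, and the conclusions of Theorem \ref{thm:peano} hold for the central trajectories.
\item Every periodic trajectory can be cut into at most three arcs, each of which, suitably parametrized, stays within a fixed distance of a Peano arc. The distance depends only on $x$.
\item There are periodic trajectories with $\tau\to\pi$ whose affine images, suitably parametrized, converge uniformly to a closed curve made of finitely many Peano arcs. In particular, this curve fills a set that is the closure of its interior.
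\end{enumerate}
\end{theorem}

\begin{proof}
(1) Apply Lemma \ref{lem:stationary} and Theorem \ref{thm:peano}. A diameter crosses every folded tile, since the tiles are acute. So when only one trajectory folds into it, that trajectory visits every tile.

(2) A periodic trajectory has $\kappa>0$, and is the boundary walk of a component $Y$ of $\G_0(\kappa)$. A small change of $s$ does not change the tiles that it crosses. So we may assume that Theorem \ref{thm:peano}(1) holds for $\Pi_s$.

Compare its coloring with the central coloring for the same $s$. They differ only at vertices with level in $(1-\kappa,1)$. A tile crossed by the trajectory has a vertex in $Y$, so if it also has a vertex of that kind, then one of its edges is a port of $Y$. The trajectory crosses each port once, and by Lemma \ref{lem:ports} there are at most three. Cut the trajectory at these crossings. Apart from its first and last tile, each arc crosses the same edges as an arc of the central trajectory. Now apply Theorem \ref{thm:peano}(1).

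(3) First we find components of all sizes. Fix a typical $s$ and an integer $N\ge2$. The black clusters for $\kappa=0$ are infinite, so for some $\kappa>0$ there is a cluster with at least $N$ vertices. Take a smallest such cluster, over all $\kappa>0$. Its highest vertex has at most three edges. Removing this vertex leaves at most three clusters for a larger $\kappa$, each with fewer than $N$ vertices. So our cluster has between $N$ and $3N$ vertices. Its boundary trajectory $\gamma_N$ has period comparable to $N$. By Lemma \ref{lem:ports}, its parameter $\kappa$ tends to $0$ as $N\to\infty$.

We now use the notation of \S\ref{sec:peano}. The restrictions of $\Phi_x$ to the steps of level $0$ are finitely many curves, one for each $\alpha\in\A$. Call them the \emph{basic arcs} of $\omega$. With their durations, they form a measurable function of $\omega$ with values in a separable metric space. By Poincar\'e recurrence, for almost every $\omega$ there are $n_k\to\infty$ such that the basic arcs of $S^{n_k}\omega$ converge to those of $\omega$.

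Take $N=\lceil L_{n_k}\rceil$, translate $\gamma_N$ to pass through the origin, and apply $A_{n_k}$. By (2) and \eqref{eq:shadow}, the result is within $O(\|D_{n_k}\|)=o(1)$ of a chain of translated subarcs of basic arcs of $S^{n_k}\omega$. The total duration of the chain lies between two positive constants, so it has boundedly many pieces. Along a subsequence, the letters of the pieces are constant and their endpoints converge. The limit is a closed curve of positive duration, made of translated subarcs of basic arcs of $\omega$. These are Peano arcs, by Proposition \ref{prop:inj}.
\end{proof}

\end{document}
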